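\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\Hil}{\mathcal H}
\newcommand{\C}{\mathbf C}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ind}{Ind}

\title{Induced Representations and Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a locally compact group acting Weyl-transitively on a building of arbitrary Coxeter type, with compact open
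chamber stabilizer $B$. We show that every representation of the hypergroup $B\backslash G/B$ induces a unitary
representation of $G$. This extends the unitarity theorem of Barbasch and Moy from $p$-adic groups to all such groups,
in particular to Kac--Moody groups. The proof is a local-to-global principle for Hermitian forms over CAT(0) spaces,
which needs no group and also applies to spatial hypergroupoids. We deduce that property~(T) for a unimodular group
acting properly and cocompactly on a regular building depends only on the type and the parameters of the building, and
we find the exact threshold for several families, including all thick $2$-spherical buildings of rank three.

\medskip
\noindent{\it Key words:} induced representations; hypergroups; Hecke algebras; buildings; property (T)

\noindent{\it 2020 Mathematics Subject Classification:} 22D30; 22D25; 20E42; 20C08; 22D55
\end{abstract}

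\section{Introduction}

In M.~Rieffel's theory~\cite{rie}, one induces a representation of a $*$-algebra by tensoring it with a bimodule which
carries an algebra-valued inner product. The outcome is a vector space with a Hermitian form, and the construction
succeeds when this form is positive. For a subgroup of a locally compact group, positivity is automatic. It is no longer
so for a double coset hypergroup $K\backslash G/K$, nor for the spatial hypergroupoids $H=(X*X)/G$ of R.D.~Holkar and
J.~Renault~\cite{hr,ren}. This led Renault to ask in~\cite[Section~4]{ren} which representations of $C_c(H)$ induce
representations of $G$. The deepest positive answer is a theorem of D.~Barbasch and A.~Moy~\cite{bm1,bm2}: for the
Iwahori subgroup of a split $p$-adic group, all irreducible representations do. Its proof, like those of its later
extensions, relies on the Langlands classification and on the theory of tempered representations. These tools are not
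available for the other groups with a Tits system, such as Kac--Moody groups over finite fields.

We shall see that the positivity is a consequence of non-positive curvature. In Section~\ref{s2}, after a review of
earlier work, we prove a local-to-global principle for Hermitian forms over a CAT(0) space. It says in particular that a
kernel on a building which is multiplicative along minimal galleries is positive as soon as it is positive on the
spherical residues. In Section~\ref{s3}, we answer Renault's question for the hypergroup of a building of any Coxeter
type: every representation induces (Theorems~\ref{hecke} and~\ref{main}). The same principle gives a class of spatial
hypergroupoids with this property, which includes those defined by the Moy--Prasad subgroups of any depth. In
Section~\ref{s4}, we use the representations so obtained to study Kazhdan's property~(T). It turns out to depend only on
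the Hecke algebra of the building (Theorem~\ref{T}), and the known sufficient condition by angles becomes necessary in
several families (Theorem~\ref{threshold}). For example, the complete Kac--Moody group over ${\bf F}_q$ whose Dynkin
diagram is the complete graph on $n\ge3$ vertices has property~(T) if and only if $q\ge(n-1)^2-2$.

Our locally compact groups are second countable and unimodular, and $|A|$ is the Haar measure of a subset $A$. Hermitian
forms are linear in the second variable and may be degenerate or indefinite. A subspace is {\it positive} if
$\langle v,v\rangle\ge0$ for each of its vectors. A matrix is {\it strictly positive} if it is positive and invertible.
A {\it representation} of a $*$-algebra is a non-degenerate $*$-representation by bounded operators on a Hilbert space.
Given a set $X$ and a Hilbert space $E$, a {\it kernel} is a map $k:X\times X\to{\mathcal L}(E)$ such that
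$k(b,a)=k(a,b)^*$. It defines a Hermitian form on the algebraic direct sum $E^{(X)}$ by
\begin{gather}\label{form}
\langle 1_a\otimes\xi,1_b\otimes\eta\rangle=\langle\xi,k(a,b)\eta\rangle,
\end{gather}
and it is called {\it positive} if this form is positive.

Our reference for buildings is~\cite{ab}. Let $(W,S)$ be a Coxeter system with $S$ finite, length function $\ell$ and
Coxeter matrix $(m_{st})$. A {\it building} of type $(W,S)$ is viewed as a set $\Delta$ of chambers with a Weyl distance
$\delta:\Delta\times\Delta\to W$. The gallery distance is $\ell(c,d)=\ell(\delta(c,d))$. We say that $p$ is {\it between}
$c$ and $d$ if $\ell(c,d)=\ell(c,p)+\ell(p,d)$; then $\delta(c,d)=\delta(c,p)\delta(p,d)$. A {\it residue} of type
$J\subset S$ is a class of the relation $\delta(c,d)\in W_J$, where $W_J$ is the subgroup generated by $J$. It is
{\it spherical} if $W_J$ is finite, and it is an {\it $s$-panel} if $J=\{s\}$. Given a residue $R$ of type $J$ and a
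chamber $d$, there is a unique $p\in R$ such that $\ell(s\delta(p,d))>\ell(\delta(p,d))$ for all $s\in J$. It is written
$\proj_Rd$, and it is between $c$ and $d$ for all $c\in R$~\cite[Section~5.3]{ab}. All our buildings are {\it locally
finite}, i.e.\ their panels, hence their spherical residues, are finite. The building is {\it regular} with parameters
$(q_s)_{s\in S}$ if every $s$-panel has $q_s+1$ chambers; it is then {\it thick} if $q_s\ge2$ for all $s$.

Let $\Delta$ be regular and let $T_w$ be the matrix with $T_w(c,d)=1$ if $\delta(c,d)=w$ and $T_w(c,d)=0$ otherwise. One
has $T_w^*=T_{w^{-1}}$, and $T_vT_w=T_{vw}$ when $\ell(vw)=\ell(v)+\ell(w)$. These matrices form a basis of the {\it Hecke
algebra} $\A$, which is presented by the generators $T_s$, the braid relations and $(T_s-q_s)(T_s+1)=0$
(see~\cite{par}). Thus the $*$-algebra $\A$ depends only on $(W,S)$ and $(q_s)$. The rows of $T_w$ have sum
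$q_w=q_{s_1}\cdots q_{s_n}$, where $w=s_1\cdots s_n$ is a reduced expression. We put
\begin{gather*}
\ve_w=\frac{T_w}{q_w},\qquad P_s=\frac{q_s-T_s}{q_s+1}.
\end{gather*}
The $P_s$ are self-adjoint projections. A product $\ve_v\ve_w$ is a convex combination of the $\ve_u$. This makes $W$ a
discrete hypergroup, with Haar measure $(q_w)$ and convolution algebra $\A$, which we call the {\it hypergroup of the
building}.

\section{Convex systems}\label{s2}

\subsection{Previous results}\label{previous}

Examples of R.~Jewett and P.~Hermann, recalled in~\cite{ren}, show that a representation of $K\backslash G/K$ need not
induce (see~\cite{her}). For $K$ compact and open, R.~Hall~\cite{hall} stated the problem as the positivity of an inner
product and studied it for $SL_2({\bf Q}_p)$; positivity fails when $K=SL_2({\bf Z}_p)$. Sufficient conditions were
obtained by S.~Kaliszewski, M.~Landstad and J.~Quigg~\cite{klq} and by R.~Palma~\cite{pal}. They are of the nature of an
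Ore condition or of the symmetry of a group algebra, and they do not apply to groups such as $SL_3({\bf Q}_p)$.

For reductive $p$-adic groups, the theorem of Barbasch and Moy was extended by Barbasch and D.~Ciubotaru~\cite{bc}, and
then by Ciubotaru~\cite{ciu} to all Bushnell--Kutzko types which satisfy a rigidity condition. The common method goes
back to D.~Vogan~\cite{vog}. One deforms the Langlands parameter, expresses the signature of the form in terms of tempered
characters, and concludes by a linear independence theorem. Outside the $p$-adic case, D.~Cartwright, W.~M\l otkowski and
T.~Steger~\cite{cms} studied the spherical functions of positive type on arbitrary buildings of type $\tilde A_2$. We know
of no earlier result for general Coxeter type.

Two other lines of work lie behind this section. The first one is M.~Bo\.zejko's Markov product of positive
kernels~\cite{boz}, of which Lemma~\ref{gluing} is a variant, and the theorem of Bo\.zejko and R.~Speicher~\cite{bsp} on
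multiplicative functions on finite Coxeter groups. The second one is the theory of coefficient systems on Bruhat--Tits
buildings of P.~Schneider and U.~Stuhler~\cite{ss}, developed by R.~Meyer and M.~Solleveld~\cite{ms} and by
R.~Bezrukavnikov, D.~Kazhdan and Y.~Varshavsky~\cite{bkv}. Our definition is modelled on the consistent systems of
idempotents of~\cite{ms}, and CAT(0) geodesics are used in that theory by M.~Bestvina and G.~Savin~\cite{bs}. These
authors are concerned with resolutions and projectors, whereas we are concerned with the sign of a form.

\subsection{Definition}

Let $Y$ be a CAT(0) space which is {\it proper}, i.e.\ whose closed balls are compact. We write $[x,z]$ for the geodesic
segment from $x$ to $z$, and $(x,z)$ for this segment without its endpoints. If $y\in[x,z]$ and
$\dist(x,y)=t\dist(x,z)$, then for all $o\in Y$,
\begin{gather}\label{cat}
\dist(o,y)^2\le(1-t)\dist(o,x)^2+t\dist(o,z)^2-t(1-t)\dist(x,z)^2.
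\end{gather}

\begin{Definition}\label{system}
Let $V$ be a vector space with a Hermitian form. A family $(V_x)_{x\in Y}$ of subspaces of $V$ is a {\it convex system}
if
\begin{enumerate}\itemsep=0pt
\item[(i)] every $x\in Y$ has a neighborhood whose points $y$ satisfy $V_y\subset V_x$;
\item[(ii)] for all $x\ne z$ in $Y$ and all $v\in V_z$, there exist $y\in(x,z)$ and $v'\in V_x\cap V_y$ such that $v-v'$
is orthogonal to $V_x$.
\end{enumerate}
\end{Definition}

Condition (ii) says that the projection of $V_z$ to $V_x$ lies in the part of $V_x$ which faces $z$.

\subsection{Examples}

Our first example comes from subgroups. Recall that a representation of a totally disconnected group on a vector space
is {\it smooth} if every vector has an open stabilizer.

\begin{Definition}\label{family}
Let $G$ be a totally disconnected locally compact group acting on $Y$ by isometries. A family $(U_x)_{x\in Y}$ of compact
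open subgroups is {\it convex} if
\begin{enumerate}\itemsep=0pt
\item[(i)] $gU_xg^{-1}=U_{gx}$ for all $g\in G$ and $x\in Y$;
\item[(ii)] every $x\in Y$ has a neighborhood whose points $y$ satisfy $U_x\subset U_y$;
\item[(iii)] $U_y\subset U_xU_z$ whenever $y\in[x,z]$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{subgroups}
Let $(U_x)$ be a convex family and let $V$ be a smooth representation of $G$ with an invariant Hermitian form. Then the
spaces of fixed vectors $V_x=V^{U_x}$ form a convex system.
\end{Lemma}

\begin{proof}
Condition (i) of Definition~\ref{system} is clear. Let $e_U$ denote averaging over a compact subgroup $U$; it is a
self-adjoint idempotent of $V$ with range $V^U$. Given $x\ne z$ and $v\in V_z$, put $v'=e_{U_x}v$, so that $v-v'$ is
orthogonal to $V_x$. Choose $y\in(x,z)$ with $U_x\subset U_y$. Since $U_y\subset U_xU_z$, we have
$U_y=U_x(U_y\cap U_z)$. Therefore $e_{U_y}v=e_{U_x}e_{U_y\cap U_z}v=v'$, and $v'\in V_y$.
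\end{proof}

Our second example involves no group.

\begin{Definition}
A kernel $k$ on a building $\Delta$ is {\it multiplicative} if $k(c,c)=1$ for all $c$, and $k(c,d)=k(c,p)k(p,d)$ whenever
$p$ is between $c$ and $d$.
\end{Definition}

The space $Y$ will be the {\it Davis realization} of $\Delta$. We use the following facts, for which we refer
to~\cite{dav} and~\cite[Chapter~12]{ab}.
\begin{enumerate}\itemsep=0pt
\item[a)] $Y$ is a proper CAT(0) space with a locally finite covering by non-empty compact sets $Y_c$, $c\in\Delta$. For
each $x\in Y$, the set $R(x)=\{c:x\in Y_c\}$ is a spherical residue.
\item[b)] For $\Omega\subset\Delta$, put $Y_\Omega=\bigcup_{c\in\Omega}Y_c$. If $\Sigma$ is an apartment, $Y_\Sigma$ is
convex.
\item[c)] A reflection $\rho$ of $\Sigma$ acts isometrically on $Y_\Sigma$, with $\rho Y_c=Y_{\rho c}$. If $\alpha$ and
$\alpha'$ are the two halves of $\Sigma$ which it defines, its set of fixed points is $Y_\alpha\cap Y_{\alpha'}$.
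\end{enumerate}
It follows from a) that $R(y)\subset R(x)$ for all $y$ near $x$. It follows from c) that $Y_{\alpha'}$ is convex. Indeed,
a segment with endpoints in $Y_{\alpha'}$ which left this set would contain a subsegment with fixed endpoints and an
interior point which is not fixed, in contradiction with the uniqueness of geodesics.

\begin{Lemma}\label{gate}
Let $y\in[x,z]$ be such that $R(y)\subset R(x)$. Then $\proj_{R(x)}d\in R(y)$ for all $d\in R(z)$.
\end{Lemma}

\begin{proof}
Choose an apartment $\Sigma$ containing $d$ and a chamber of $R(x)$. By b), $y\in Y_\Sigma$. Among the chambers of
$\Sigma\cap R(y)$, let $p$ be one which minimizes $\ell(p,d)$. It belongs to $R(x)$. If it is not $\proj_{R(x)}d$, there
is a chamber $p'\in\Sigma\cap R(x)$ adjacent to $p$ with $\ell(p',d)<\ell(p,d)$. Let $\rho$ be the reflection of $\Sigma$
which exchanges $p$ and $p'$, and let $\alpha\ni p$ and $\alpha'\ni p'$ be its two halves. Then $d\in\alpha'$. Thus
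$x\in Y_{p'}$ and $z\in Y_d$ belong to the convex set $Y_{\alpha'}$, and so does $y$. Since $y\in Y_p\subset Y_\alpha$, it
is fixed by $\rho$. Hence $y\in\rho Y_p=Y_{p'}$, which contradicts the choice of $p$.
\end{proof}

\begin{Lemma}\label{kernels}
Let $k:\Delta\times\Delta\to{\mathcal L}(E)$ be a multiplicative kernel and let $V=E^{(\Delta)}$ carry the
form~\eqref{form}. Then the subspaces $V_x=E^{(R(x))}$ form a convex system over the Davis realization.
\end{Lemma}

\begin{proof}
Condition (i) has been noted above. Let $x\ne z$ and $v=\sum_{d\in R(z)}1_d\otimes\eta_d$. Choose $y\in(x,z)$ with
$R(y)\subset R(x)$. Write $p_d=\proj_{R(x)}d$ and
\begin{gather*}
v'=\sum_{d\in R(z)}1_{p_d}\otimes k(p_d,d)\eta_d.
\end{gather*}
By Lemma~\ref{gate}, $v'\in V_y\subset V_x$. For $c\in R(x)$, the chamber $p_d$ is between $c$ and $d$, so that
$k(c,d)=k(c,p_d)k(p_d,d)$. This shows that $v-v'$ is orthogonal to $V_x$.
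\end{proof}

\subsection{The positivity theorem}

\begin{Lemma}\label{gluing}
Let $A$ and $B$ be positive subspaces of $V$. Assume that $A$ is spanned by vectors $a$ for which there exists
$a'\in A\cap B$ with $a-a'$ orthogonal to $B$. Then $A+B$ is positive.
\end{Lemma}

\begin{proof}
By linearity, every $a\in A$ admits such an $a'$. For $b\in B$, the vector $a+b$ is the sum of the two orthogonal vectors
$a-a'\in A$ and $a'+b\in B$.
\end{proof}

\begin{Theorem}\label{positivity}
Let $(V_x)_{x\in Y}$ be a convex system over a proper {\rm CAT(0)} space. If every $V_x$ is positive, then
$\sum_{x\in Y}V_x$ is positive.
\end{Theorem}

\begin{proof}
For $Z\subset Y$, write $V(Z)=\sum_{x\in Z}V_x$. Fix $o\in Y$, and let $D_r$ and $O_r$ be the closed and the open ball of
center $o$ and radius $r$. We make two observations.

First, for every $r\ge0$ there exists $r'>r$ such that $V(D_{r'})=V(D_r)$. Indeed, by condition~(i), there is an open set
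$N\supset D_r$ with $V(N)=V(D_r)$, and by compactness $N$ contains some $D_{r'}$ with $r'>r$.

Second, if $r>0$ and $V(O_r)$ is positive, then $V(D_r)$ is positive. To see this, let $x_1,\dots,x_n$ be distinct points
of $D_r\setminus O_r$ and put $Z_i=O_r\cup\{x_1,\dots,x_i\}$. It suffices to show by induction on $i$ that $V(Z_i)$ is
positive. Put $x=x_i$, $A=V(Z_{i-1})$ and $B=V_x$. Let $z\in Z_{i-1}$ and $v\in V_z$. Condition~(ii) gives $y\in(x,z)$ and
$v'\in V_x\cap V_y$ such that $v-v'$ is orthogonal to $B$. Since $x$ and $z$ are distinct points of $D_r$,
inequality~\eqref{cat} shows that $y\in O_r$. Hence $v'\in A\cap B$. By Lemma~\ref{gluing}, $A+B=V(Z_i)$ is positive.

Now let $I$ be the set of $r\ge0$ such that $V(D_r)$ is positive. It is an interval which contains $0$. By the first
observation, it has no largest element. If it had a finite supremum $r$, then $V(O_r)$ would be an increasing union of
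positive subspaces, and the second observation would give $r\in I$. Therefore $I=[0,\infty)$.
\end{proof}

Together with Lemma~\ref{kernels}, this gives:

\begin{Theorem}\label{local}
A multiplicative kernel on a building is positive if and only if its restriction to every spherical residue is positive.
\end{Theorem}

\begin{Remark}
This has some content even for the thin building $\Delta=W$. Let $(t_s)_{s\in S}$ be self-adjoint contractions which
satisfy the braid relations, and put $t_w=t_{s_1}\cdots t_{s_n}$ for a reduced expression of $w$. Bo\.zejko and
Speicher~\cite{bsp} prove that $w\mapsto t_w$ is of positive type when $W$ is finite. By Theorem~\ref{local}, the same
then holds for every Coxeter group.
\end{Remark}

\section{Induced representations}\label{s3}

\subsection{Construction of the induced space}\label{construction}

We first write Rieffel's construction in terms of kernels. Nothing in this subsection is new (compare~\cite{hall,hr,rie}).
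Let $G$ act on a countable set $X$ with compact open stabilizers $G_a$, and endow $X$ with the counting measure. The
spatial hypergroupoid $H=(X\times X)/G$ is then discrete; we write $[a,b]$ for the orbit of $(a,b)$. Its $*$-algebra
$C_c(H)$ consists of the $G$-invariant matrices $F:X\times X\to\C$ supported on finitely many orbits, with the matrix
product and adjoint. When $X=G/K$, $H$ is the hypergroup $K\backslash G/K$.

A unitary representation $(\pi,\Hil)$ of $G$ gives a representation $\pi^X$ of $C_c(H)$. It acts on the Hilbert space of
equivariant maps $f:X\to\Hil$ of finite norm, according to
\begin{gather*}
\|f\|^2=\sum_{[a]\in X/G}|G_a|^{-1}\|f(a)\|^2,\qquad \big(\pi^X(F)f\big)(a)=\sum_{b\in X}F(a,b)f(b).
\end{gather*}
By grouping the terms along the orbits of $G_a$, we obtain
\begin{gather}\label{sesqui}
\big\langle f,\pi^X(F)f'\big\rangle=\sum_{[a,b]\in H}|G_a\cap G_b|^{-1}F(a,b)\langle f(a),f'(b)\rangle.
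\end{gather}
This formula and the Cauchy--Schwarz inequality show that $\pi^X$ is a representation and that it is bounded for the
I-norm of~\cite{ren}. The completion of $C_c(H)$ for the representations $\pi^X$ is denoted by $C_G^*(H)$. It is a
quotient of the completion $C^*(H)$ for all I-bounded representations.

To go in the other direction, let $e_{a,b}$ be the matrix units and put
\begin{gather*}
\theta(a,b)=\int_Ge_{ga,gb}\,dg=|G_a\cap G_b|\,1_{[a,b]}\in C_c(H).
\end{gather*}
For $g\in G$ and $F\in C_c(H)$, we have
\begin{gather*}
\theta(ga,gb)=\theta(a,b),\qquad\theta(a,b)^*=\theta(b,a),\qquad\theta(c,a)F=\sum_bF(a,b)\theta(c,b).
\end{gather*}
Given a representation $L$ of $C_c(H)$ on $E$, endow $E^{(X)}$ with the form defined by the kernel $L\circ\theta$, and let
$V_L$ be its quotient by the radical of the form. Let $J_a\xi$ be the image of $1_a\otimes\xi$. The formula $gJ_a=J_{ga}$
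defines a smooth representation of $G$ on $V_L$ which preserves the form. The last identity above gives
\begin{gather}\label{balanced}
J_aL(F)=\sum_bF(a,b)J_b,\qquad\text{in particular}\qquad J_aL(\theta(a,b))=\int_{G_a}gJ_b\,dg.
\end{gather}
Thus averaging over $G_a$ maps $V_L$ into $J_aE$, whence
\begin{gather}\label{fixed}
V_L^{G_a}=J_aE.
\end{gather}
This subspace is positive, because $\theta(a,a)$ is a positive multiple of the projection $1_{[a,a]}$.

\begin{Definition}
We say that $L$ {\it induces} if $V_L$ is positive, i.e.\ if the kernel $L\circ\theta$ is positive. The completion of
$V_L$ is then a unitary representation of $G$, denoted by $\Ind L$.
\end{Definition}

\begin{Proposition}\label{rieffel}
A representation $L$ of $C_c(H)$ induces if and only if it is equivalent to some $\pi^X$. Up to equivalence,
$L\mapsto\Ind L$ and $\pi\mapsto\pi^X$ are inverse bijections between the representations which induce and the unitary
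representations $(\pi,\Hil)$ such that $\sum_a\Hil^{G_a}$ is dense. They preserve irreducibility.
\end{Proposition}

\begin{proof}
If $L=\pi^X$, then~\eqref{sesqui} gives $\langle f,L(\theta(a,b))f'\rangle=\langle f(a),f'(b)\rangle$. Hence $L$ induces,
and $J_af\mapsto f(a)$ identifies $\Ind L$ with the closure of $\sum_a\Hil^{G_a}$. Conversely, assume that $L$ induces and
let $\pi=\Ind L$. Send $\xi\in E$ to the equivariant map $a\mapsto J_a\xi$. This is an isometry, because the projections
$L(1_{[a,a]})$, $[a]\in X/G$, add up to $1$. It intertwines $L$ and $\pi^X$ by~\eqref{balanced}. By~\eqref{fixed}, it maps
the range of $L(1_{[a,a]})$ onto the space of equivariant maps supported on the orbit of $a$; hence it is onto. The last
assertion holds because both constructions preserve direct sums and both classes are closed under subrepresentations.
\end{proof}

\subsection{Hypergroupoids of convex families}

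\begin{Theorem}\label{spatial}
Let $(U_x)_{x\in Y}$ be a convex family of subgroups of $G$, and let $X$ be a countable $G$-set whose stabilizers are
exactly the subgroups $U_x$. Let $H=(X\times X)/G$. Then every representation of $C_c(H)$ induces. In particular,
$C^*(H)=C_G^*(H)$.
\end{Theorem}

\begin{proof}
Let $L$ be a representation. By~\eqref{fixed}, the spaces $V_L^{U_x}$ are positive and span $V_L$. By
Lemma~\ref{subgroups}, they form a convex system. We conclude by Theorem~\ref{positivity} and Proposition~\ref{rieffel}.
\end{proof}

\subsection{The hypergroup of a building}

Let $\Delta$ be a regular building with Hecke algebra $\A$. We identify a function $\varphi:W\to\C$ with the linear form
$\ve_w\mapsto\varphi(w)$ on $\A$. It is {\it of positive type} on the hypergroup if $\varphi(a^*a)\ge0$ for all $a\in\A$.
The next result makes no assumption on the automorphism group of $\Delta$.

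\begin{Theorem}\label{hecke}
Let $\Delta$ be a regular building of arbitrary type.
\begin{enumerate}\itemsep=0pt
\item[$(i)$] For every representation $L$ of $\A$, the kernel $(c,d)\mapsto L(\ve_{\delta(c,d)})$ is positive.
\item[$(ii)$] A function $\varphi$ is of positive type on the hypergroup of $\Delta$ if and only if $\varphi\circ\delta$ is
a positive kernel on $\Delta$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(i) The kernel is multiplicative, since $\ve_{vw}=\ve_v\ve_w$ when the lengths add. By Theorem~\ref{local}, it suffices to
consider a spherical residue $R$, of type $J$ say. Restriction of matrices to $R\times R$ identifies the span $\A_J$ of
the $T_w$, $w\in W_J$, with a unital $*$-subalgebra of the matrix algebra $M_R(\C)$. Let $\Phi:M_R(\C)\to\A_J$ be the
trace-preserving conditional expectation, that is, the orthogonal projection for the Hilbert--Schmidt inner product. The
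$T_w$ are orthogonal and the square of the norm of $T_w$ is $Nq_w$, where $N$ is the cardinality of $R$. Therefore
\begin{gather*}
\Phi(e_{c,d})=N^{-1}\ve_{\delta(c,d)}\qquad\text{for}\quad c,d\in R.
\end{gather*}
The matrix $(e_{c,d})_{c,d\in R}$ is positive and $L\circ\Phi$ is completely positive. Hence the kernel is positive on $R$.

(ii) Let $\varphi$ be of positive type. Since $\A$ is generated by $1$ and the projections $P_s$, it acts by bounded
operators in the GNS construction. Thus $\varphi(w)=\langle\xi,L(\ve_w)\xi\rangle$ for a representation $L$, and (i)
applies. For the converse, fix a chamber $o$. For all $c\in\Delta$ and $w\in W$,
\begin{gather*}
\frac1{q_w}\sum_{\delta(o,d)=w}\ve_{\delta(c,d)}=\ve_{\delta(c,o)}\ve_w.
\end{gather*}
Indeed, by induction on $\ell(w)$, it suffices to check this for $w=s\in S$ and all $o$. With $v=\delta(c,o)$, both sides
are then $\ve_{vs}$ if $\ell(vs)>\ell(v)$, and $q_s^{-1}\ve_{vs}+(1-q_s^{-1})\ve_v$ otherwise. Given $a=\sum a_w\ve_w$, put
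$f(d)=a_w/q_w$ where $w=\delta(o,d)$. The identity gives
\begin{gather*}
\varphi(a^*a)=\sum_{c,d}\overline{f(c)}f(d)\,\varphi(\delta(c,d)),
\end{gather*}
which is non-negative when $\varphi\circ\delta$ is positive.
\end{proof}

An action of $G$ on $\Delta$ is always assumed to preserve $\delta$. It is {\it Weyl-transitive} if it is transitive on
$\delta^{-1}(w)$ for every $w\in W$. For example, a group with a Tits system $(B,N)$ acts Weyl-transitively on $G/B$. If
the chamber stabilizer $B$ is compact and open, the building is automatically locally finite and regular, and the equality
$q_w=q_{w^{-1}}$ shows that $G$ is automatically unimodular. For a compact open subgroup $K$, we write $p_K$ for the
projection $|K|^{-1}1_K$ of $C^*(G)$.

\begin{Theorem}\label{main}
Let $G$ act Weyl-transitively on a building of arbitrary type, with compact open chamber stabilizer $B$, and let
$H=B\backslash G/B$.
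\begin{enumerate}\itemsep=0pt
\item[$(i)$] Every representation of $C_c(H)=\A$ induces a unitary representation of $G$.
\item[$(ii)$] Taking $B$-fixed vectors gives a bijection from the classes of irreducible unitary representations of $G$
with a non-zero $B$-fixed vector onto the classes of irreducible representations of $\A$.
\item[$(iii)$] The enveloping $C^*$-algebra of $\A$, $C^*(H)$ and $C^*_G(H)=p_BC^*(G)p_B$ coincide.
\item[$(iv)$] Let $K\supset B$ be a compact subgroup. A representation of $C_c(K\backslash G/K)=p_K\A p_K$ induces if and
only if it is equivalent to the compression of a representation $L$ of $\A$ to the range of $L(p_K)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We take $X=\Delta=G/B$ and $|B|=1$. The orbits of $G$ in $X\times X$ are the fibers of $\delta$, so that $C_c(H)=\A$. If
$\delta(c,d)=w$, then $G_c\cap G_d$ has index $q_w$ in $G_c$, and $\theta(c,d)=\ve_w$. Thus (i) is
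Theorem~\ref{hecke}(i). The other assertions follow from Proposition~\ref{rieffel}, since $\pi^{G/B}$ and $\pi^{G/K}$ are
the natural representations on $\Hil^B$ and on $\Hil^K=\pi(p_K)\Hil^B$.
\end{proof}

\subsection{Examples}\label{examples}

\noindent a) Let $G$ be a {\it complete Kac--Moody group} over ${\bf F}_q$, by which we mean the closure of the image of
Tits' Kac--Moody group in the automorphism group of its positive building~\cite{rr}. It is Weyl-transitive, with $q_s=q$
for all $s$. By Theorem~\ref{main}, its irreducible unitary representations with a non-zero $B$-fixed vector correspond
to the irreducible families of orthogonal projections $(Q_s)_{s\in S}$ such that the operators $q-(q+1)Q_s$ satisfy the
braid relations. The simplest non-trivial one is $Q_s=1$. Hence the function equal to $(-1/q)^{\ell(w)}$ on $BwB$ is a
pure function of positive type on $G$, whether or not it is square-integrable. Other families are constructed in
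Section~\ref{s4}.

\medskip
\noindent b) If a regular building of type $(W,S)$ and parameters $(q_s)$ exists, even without automorphisms, then by
Theorem~\ref{hecke}(ii) and Schur's product theorem, the pointwise product of two functions of positive type on its
hypergroup is again of positive type.

\medskip
\noindent c) Let $G$ be a connected reductive group over a non-archimedean local field and let $B$ be an Iwahori subgroup
(see~\cite{kp} for this example and the next one). The open subgroup $G_1$ generated by the parahoric subgroups has a Tits
system with Borel subgroup $B$, and $G=G_1N_G(B)$. Let $L$ be a representation of $C_c(B\backslash G/B)$. For
$n\in N_G(B)$, the graph of the map $gB\mapsto gnB$ is an element of $(G/B\times G/B)/G$, and~\eqref{balanced} gives
$J_{gnB}E\subset J_{gB}E$. Thus $V_L$ is spanned by the $J_aE$ with $a\in G_1/B$, and it is positive by
Theorem~\ref{main} applied to $G_1$. We recover the theorem of Barbasch and Moy, for split and non-split groups alike,
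with no use of the classification of representations.

\medskip
\noindent d) Let $G$ be as in c), let $Y$ be its Bruhat--Tits building and fix $r\ge0$. It is well known
(see~\cite{bs,ms,ss} for statements of this kind) that the Moy--Prasad subgroups $U_x=G_{x,r+}$ satisfy
Definition~\ref{family}. We recall the reason. For $x$ in a given apartment and for any system of positive roots,
\begin{gather*}
U_x=\Big(\prod_{\alpha>0}U_{\alpha,x}\Big)\,Z\,\Big(\prod_{\alpha<0}U_{\alpha,x}\Big).
\end{gather*}
Here $\alpha$ runs over the indivisible roots, $Z$ does not depend on $x$, and the group $U_{\alpha,x}$ is a
non-decreasing, left-continuous step function of $\alpha(x)$. This gives (ii) within an apartment, hence in $Y$, since the
stabilizer of $x$ is transitive on the apartments through $x$. To get (iii), take an apartment containing $x$ and $z$, and
choose the positive roots so that they satisfy $\alpha(x)\ge\alpha(z)$. Theorem~\ref{spatial} therefore applies to
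$X=\bigsqcup_iG/U_{x_i}$, where the $U_{x_i}$ represent the conjugacy classes in the family. Likewise, by
Lemma~\ref{subgroups} and Theorem~\ref{positivity}, an invariant form on a smooth representation $V=\sum_xV^{G_{x,r+}}$ is
positive as soon as it is positive on each $V^{G_{x,r+}}$. For irreducible representations, criteria of this kind are due
to Ciubotaru~\cite{ciu}; here $V$ need not be admissible.

\section{Property (T)}\label{s4}

The usual way to prove property (T) for a group acting on a building is to establish a spectral gap in the Hecke algebra.
This only uses the passage from $\pi$ to $\pi^\Delta$. To disprove it, one has to construct unitary representations, and
Theorem~\ref{hecke} provides them. In this section, $\Delta$ is a regular building and
\begin{gather*}
\Lambda=\sum_{s\in S}P_s\in\A.
\end{gather*}

\begin{Definition}
We say that $\A$ has a {\it spectral gap} if there exists $\lambda>0$ such that, for every representation $L$ of $\A$, the
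spectrum of $L(\Lambda)$ does not meet the interval $(0,\lambda)$.
\end{Definition}

\begin{Theorem}\label{T}
Let $G$ be a unimodular locally compact group acting on a regular building $\Delta$, with compact open chamber stabilizers
and finitely many orbits of chambers. Then $G$ has property~{\rm(T)} if and only if $\A$ has a spectral gap. In
particular, this depends only on $(W,S)$ and $(q_s)$.
\end{Theorem}

\begin{proof}
Let $\Omega$ be a set of representatives of the orbits of chambers. As $\Omega$ is finite, $\A$ is a unital
$*$-subalgebra of $C_c((\Delta\times\Delta)/G)$.

Assume that $\A$ has a spectral gap. Let $\pi$ be a unitary representation with almost invariant unit vectors $v_n$, and
let $L=\pi^\Delta$. Let $f_n$ be the equivariant map whose value at $a\in\Omega$ is the average of $v_n$ over $G_a$. For
each chamber $c$, $\|f_n(c)-v_n\|\to0$. Now $(L(P_s)f)(c)$ is the difference between $f(c)$ and the mean of $f$ over the
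$s$-panel of $c$. Hence $\|L(\Lambda)f_n\|\to0$, while $\|f_n\|$ has a positive limit. Thus $0$ is in the spectrum of
$L(\Lambda)$; being isolated, it is an eigenvalue. An eigenvector is constant on every panel, hence on $\Delta$, and its
value is a non-zero invariant vector of $\pi$.

Assume now that $\A$ has no spectral gap. There are representations $L_n$ and unit vectors $\xi_n$ orthogonal to the
kernel of $L_n(\Lambda)$ such that $\langle\xi_n,L_n(\Lambda)\xi_n\rangle\to0$. Put
$\varphi_n(w)=\langle\xi_n,L_n(\ve_w)\xi_n\rangle$. Since $L_n(P_s)\xi_n\to0$ and $\ve_s=1-(1+q_s^{-1})P_s$ acts as a
contraction, $\varphi_n\to1$ pointwise on $W$. By Theorem~\ref{hecke}, $\varphi_n\circ\delta$ is a positive kernel. As it
is $G$-invariant, there are a unitary representation $(\pi_n,\Hil_n)$ of $G$ and an equivariant map $u_n:\Delta\to\Hil_n$
such that
\begin{gather*}
\langle u_n(c),u_n(d)\rangle=\varphi_n(\delta(c,d)).
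\end{gather*}
Fix a chamber $o$. A compact subset of $G$ moves $o$ to finitely many chambers, so the unit vectors $u_n(o)$ are almost
invariant. Suppose that $G$ has property (T). By~\cite[Proposition~1.1.9]{bhv}, there are invariant vectors
$\zeta_n\in\Hil_n$ with $\|u_n(o)-\zeta_n\|\to0$. Then
\begin{gather*}
\sup_{c\in\Delta}\|u_n(c)-\zeta_n\|=\max_{a\in\Omega}\|u_n(a)-\zeta_n\|\to0,
\end{gather*}
so that $\varphi_n\to1$ uniformly on $W$. On the other hand, $M=1-\Lambda/\operatorname{card}(S)$ is a convex combination
of the $\ve_w$, because $1-P_s=(1+q_s\ve_s)/(1+q_s)$. The same holds for its powers. Hence
$\langle\xi_n,L_n(M)^j\xi_n\rangle$ belongs to the convex hull of $\varphi_n(W)$. As $j\to\infty$, it tends to $0$, since
$0\le L_n(M)\le1$ and $\xi_n$ is orthogonal to the fixed vectors of $L_n(M)$. For $n$ large, this is a contradiction.
\end{proof}

From now on, $\Delta$ is thick and {\it $2$-spherical}, i.e.\ all $m_{st}$ are finite. By the Feit--Higman
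theorem~\cite{fh}, $m_{st}\in\{2,3,4,6,8\}$ for $s\ne t$; moreover $q_s=q_t$ if $m_{st}=3$. We recall the irreducible
representations of the finite-dimensional $C^*$-algebra $\A_{\{s,t\}}$ (see~\cite[Section~8.3]{gp}). In dimension one,
$(P_s,P_t)$ is $(0,0)$ or $(1,1)$, or else, when $m_{st}$ is even, $(1,0)$ or $(0,1)$. The others have dimension two and
are indexed by the integers $1\le j<m_{st}/2$. In the $j$-th one, $P_s$ and $P_t$ have rank one and $T_sT_t$ has trace
$2\sqrt{q_sq_t}\cos(2\pi j/m_{st})$. Equivalently, the cosine $\gamma_j\in(0,1)$ of the angle between the ranges of $P_s$
and $P_t$ is given by
\begin{gather*}
\gamma_j^2=\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi j/m_{st})}{(q_s+1)(q_t+1)}.
\end{gather*}
We put $c_{st}=\gamma_1$, the largest of these cosines, if $m_{st}\ge3$, and $c_{st}=0$ if $m_{st}=2$. The {\it cosine
matrix} $C$ is the symmetric matrix indexed by $S$ with $C_{ss}=1$ and $C_{st}=-c_{st}$ for $s\ne t$.

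The following criterion comes from the work of J.~Dymara and T.~Januszkiewicz~\cite{dj}, M.~Ershov and
A.~Jaikin-Zapirain~\cite{ej} and M.~Kassabov~\cite{kas}; see also I.~Oppenheim~\cite{opp}. We include the short proof.

\begin{Proposition}\label{angles}
If $C$ is strictly positive, then $\A$ has a spectral gap.
\end{Proposition}

\begin{proof}
Let $L$ be a representation, $\xi$ a vector and $\xi_s=L(P_s)\xi$. The inequality
$\operatorname{Re}\langle\xi_s,\xi_t\rangle\ge-c_{st}\|\xi_s\|\|\xi_t\|$ holds in each irreducible representation of
$\A_{\{s,t\}}$. By the Cauchy--Schwarz inequality, it holds in their direct sums, hence in $L$. If $\lambda>0$ is the least
eigenvalue of $C$, we get
\begin{gather*}
\|L(\Lambda)\xi\|^2\ge\sum_{s,t}C_{st}\|\xi_s\|\|\xi_t\|\ge\lambda\sum_s\|\xi_s\|^2=\lambda\langle\xi,L(\Lambda)\xi\rangle.
\end{gather*}
Thus $L(\Lambda)^2\ge\lambda L(\Lambda)$.
\end{proof}

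In the other direction, we use a version with multiplicities of the reflection representation of C.~Curtis, N.~Iwahori and
R.~Kilmoyer~\cite{cik}. Let $E=\C^S$, with its basis $(e_s)$. Let $\mathcal U$ be the set of families
$U=(U_{st})_{s\ne t}$ of operators on $E$ such that $U_{ts}=U_{st}^*$, where $U_{st}$ is unitary if $m_{st}=3$ and is a
partial isometry of rank one if $m_{st}$ is even. Let $\Gamma(U)$ be the self-adjoint operator on $E^S$ with diagonal
blocks $1$ and off-diagonal blocks $-c_{st}U_{st}$.

\begin{Lemma}\label{reflection}
If $C$ is not strictly positive and $\Gamma(U)$ is strictly positive for some $U\in\mathcal U$, then $\A$ has no spectral
gap.
\end{Lemma}

\begin{proof}
We first show that, whenever $\Gamma(U)$ is strictly positive, its spectrum is that of $L(\Lambda)$ for some
representation $L$. Let $E'$ be $E^S$ with the inner product $\langle\xi,\Gamma(U)\eta\rangle$. The coordinate maps
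$i_s:E\to E'$ are isometries and $i_s^*i_t=-c_{st}U_{st}$ for $s\ne t$. Put $Q_s=i_si_s^*$. If $m_{st}=2$, then $Q_sQ_t=0$.
If $m_{st}\ge3$, let $\eta$ run over an orthonormal basis of the initial space of $U_{st}$. The planes spanned by $i_t\eta$
and $i_sU_{st}\eta$ are mutually orthogonal and invariant under $Q_s$ and $Q_t$. In each of them, the ranges of these
projections are two lines whose angle has cosine $c_{st}$. The orthogonal complement of the planes is the sum of
$i_t(\ker U_{st})$, $i_s(\ker U_{st}^*)$ and $\ker Q_s\cap\ker Q_t$. There, $(Q_s,Q_t)$ is $(0,1)$, $(1,0)$ and $(0,0)$
respectively, and the first two spaces are zero if $m_{st}=3$. In all cases, $(Q_s,Q_t)$ is a direct sum of pairs from the
list above, so that the braid relations hold. Hence $L(P_s)=Q_s$ defines a representation of $\A$. If $i:E^S\to E'$ is the
identity map, then $L(\Lambda)=ii^*$ and $\Gamma(U)=i^*i$ have the same spectrum.

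Next, let $U^0_{st}$ be the identity if $m_{st}=3$, and the projection onto a fixed unit vector $e$ if $m_{st}$ is even. The
restriction of $\Gamma(U^0)$ to $(\C e)^S$ is $C$, so that the least eigenvalue of $\Gamma(U^0)$ is at most $0$. The space
$\mathcal U$ is connected, being a product of unitary groups and of spaces of complex partial isometries of rank one. The
least eigenvalue of $\Gamma(U)$ is a continuous function on $\mathcal U$ which takes a positive value. Therefore it takes
arbitrarily small positive values.
\end{proof}

\begin{Theorem}\label{threshold}
Let $\Delta$ be a thick $2$-spherical regular building and let $G$ be as in Theorem~{\rm\ref{T}}. Assume that one of the
following conditions holds:
\begin{enumerate}\itemsep=0pt
\item[$(i)$] no $m_{st}$ is equal to $3$;
\item[$(ii)$] $m_{st}\in\{2,3\}$ for all $s\ne t$, $q_s=q$ for all $s$, and the least eigenvalue of the adjacency matrix of
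the Coxeter graph is larger than $-(q+1)/\sqrt q$;
\item[$(iii)$] $S$ has three elements.
\end{enumerate}
Then $G$ has property~{\rm(T)} if and only if the cosine matrix is strictly positive.
\end{Theorem}

\begin{proof}
By Theorem~\ref{T}, Proposition~\ref{angles} and Lemma~\ref{reflection}, it suffices to find $U\in\mathcal U$ such that
$\Gamma(U)$ is strictly positive.

(i) Let $U_{st}$ send $e_s$ to $e_t$ and the other basis vectors to $0$. Then $\Gamma(U)$ couples the vector $e_t$ of the
$s$-th copy of $E$ only with the vector $e_s$ of the $t$-th copy. Its eigenvalues are $1$ and the numbers $1\pm c_{st}$.

(ii) Take $U_{st}=-1$ when $m_{st}=3$; the other $U_{st}$ play no role. If $A$ is the adjacency matrix, then
$\Gamma(U)=\big(1+\frac{\sqrt q}{q+1}A\big)\otimes1$.

(iii) Since $q_s,q_t\ge2$, we have $(q_s+q_t)/((q_s+1)(q_t+1))\le4/9$ and $q_s/(q_s+1)^2\le2/9$. Hence $c_{st}^2\le2/9$ if
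$m_{st}=3$, and $c_{st}^2\le(4+2\sqrt2)/9<7/9$ in all cases, because $m_{st}\le8$. Write $S=\{1,2,3\}$. If the number of
pairs with $m_{st}=3$ is $0$ or $3$, we are in case (i) or (ii).

Suppose that $\{1,2\}$ is the only such pair. Take $U_{12}=1$, and let $U_{13}$ and $U_{23}$ be the projections onto $e_1$
and $e_2$. Then $\Gamma(U)$ is the direct sum of its restrictions to the three spaces $(\C e_j)^S$. Their eigenvalues are
$1$ and $1\pm(c_{12}^2+b^2)^{1/2}$, where $b$ is $c_{13}$, $c_{23}$ or $0$. They are positive by the above estimates.

Suppose that the pairs are $\{1,2\}$ and $\{1,3\}$, and put $a=c_{12}=c_{13}$. Take $U_{12}=U_{13}=1$, and let $-U_{23}$ be
the projection onto $e_1$. Then $\Gamma(U)$ is a direct sum of matrices
\begin{gather*}
\begin{pmatrix}1&-a&-a\\-a&1&b\\-a&b&1\end{pmatrix},\qquad\text{where}\quad b\in\{c_{23},0\}.
\end{gather*}
Their leading minors $1$, $1-a^2$ and $(1-b)(1+b-2a^2)$ are positive.
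\end{proof}

In rank three, the condition reads $c_{12}^2+c_{13}^2+c_{23}^2+2c_{12}c_{13}c_{23}<1$. This decides property~(T) for all
uniform lattices of thick regular Fuchsian buildings with compact triangular chambers. For the type $(4,4,4)$ and equal
parameters $q$, for instance, it holds if and only if $q\ge6$.

\begin{Corollary}
Let $n\ge3$ and let $G$ be the complete Kac--Moody group over ${\bf F}_q$ whose Cartan matrix has size $n$ and all its
off-diagonal entries equal to $-1$. Then $G$ has property~{\rm(T)} if and only if $q\ge(n-1)^2-2$.
\end{Corollary}

\begin{proof}
The Coxeter graph is complete and its eigenvalues are $n-1$ and $-1$, so that Theorem~\ref{threshold}(ii) applies. The
cosine matrix is strictly positive if and only if $(n-1)\sqrt q<q+1$, that is, $(n-1)^2<q+2+1/q$.
\end{proof}

\begin{Remark}
Property (T) passes from a group to the closure of any of its homomorphic images. Hence, below this threshold, the
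discrete Kac--Moody group does not have it either, although its type is $2$-spherical. For $n=4$, this concerns
$q=2,3,4,5$. We do not know whether the strict positivity of the cosine matrix is necessary for every $2$-spherical type.
By Theorem~\ref{T}, this is now a question about the Hecke algebra alone.
\end{Remark}

\begin{thebibliography}{99}
\footnotesize\itemsep=1pt

\bibitem{ab}
Abramenko P., Brown K.S., Buildings. Theory and applications, \textit{Graduate Texts in Mathematics}, Vol.~248, Springer,
New York, 2008.

\bibitem{bc}
Barbasch D., Ciubotaru D., Unitary equivalences for reductive $p$-adic groups, \textit{Amer. J. Math.} \textbf{135}
(2013), 1633--1674.

\bibitem{bm1}
Barbasch D., Moy A., A unitarity criterion for $p$-adic groups, \textit{Invent. Math.} \textbf{98} (1989), 19--37.

\bibitem{bm2}
Barbasch D., Moy A., Reduction to real infinitesimal character in affine Hecke algebras, \textit{J.~Amer. Math. Soc.}
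\textbf{6} (1993), 611--635.

\bibitem{bhv}
Bekka B., de la Harpe P., Valette A., Kazhdan's property (T), \textit{New Mathematical Monographs}, Vol.~11, Cambridge
University Press, Cambridge, 2008.

\bibitem{bs}
Bestvina M., Savin G., Bounded contractions for affine buildings, \textit{Proc. Amer. Math. Soc.} \textbf{148} (2020),
875--883.

\bibitem{bkv}
Bezrukavnikov R., Kazhdan D., Varshavsky Y., On the depth $r$ Bernstein projector, \textit{Selecta Math. (N.S.)}
\textbf{22} (2016), 2271--2311.

\bibitem{boz}
Bo\.zejko M., Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality,
\textit{Studia Math.} \textbf{95} (1989), 107--118.

\bibitem{bsp}
Bo\.zejko M., Speicher R., Completely positive maps on Coxeter groups, deformed commutation relations, and operator
spaces, \textit{Math. Ann.} \textbf{300} (1994), 97--120.

\bibitem{cms}
Cartwright D.I., M\l otkowski W., Steger T., Property (T) and $\tilde A_2$ groups, \textit{Ann. Inst. Fourier (Grenoble)}
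\textbf{44} (1994), 213--248.

\bibitem{ciu}
Ciubotaru D., Types and unitary representations of reductive $p$-adic groups, \textit{Invent. Math.} \textbf{213} (2018),
237--269.

\bibitem{cik}
Curtis C.W., Iwahori N., Kilmoyer R., Hecke algebras and characters of parabolic type of finite groups with
$(B,N)$-pairs, \textit{Inst. Hautes \'Etudes Sci. Publ. Math.} \textbf{40} (1971), 81--116.

\bibitem{dav}
Davis M.W., Buildings are CAT(0), in Geometry and Cohomology in Group Theory (Durham, 1994), \textit{London Math. Soc.
Lecture Note Ser.}, Vol.~252, Cambridge University Press, Cambridge, 1998, 108--123.

\bibitem{dj}
Dymara J., Januszkiewicz T., Cohomology of buildings and their automorphism groups, \textit{Invent. Math.} \textbf{150}
(2002), 579--627.

\bibitem{ej}
Ershov M., Jaikin-Zapirain A., Property (T) for noncommutative universal lattices, \textit{Invent. Math.} \textbf{179}
(2010), 303--347.

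\bibitem{fh}
Feit W., Higman G., The nonexistence of certain generalized polygons, \textit{J.~Algebra} \textbf{1} (1964), 114--131.

\bibitem{gp}
Geck M., Pfeiffer G., Characters of finite Coxeter groups and Iwahori--Hecke algebras, \textit{London Mathematical Society
Monographs, New Series}, Vol.~21, Oxford University Press, New York, 2000.

\bibitem{hall}
Hall R.W., Hecke $C^*$-algebras, Ph.D.~thesis, Pennsylvania State University, 1999.

\bibitem{her}
Hermann P., Representations of double coset hypergroups and induced representations, \textit{Manuscripta Math.}
\textbf{88} (1995), 1--24.

\bibitem{hr}
Holkar R.D., Renault J., Hypergroupoids and $C^*$-algebras, \textit{C.~R.~Math. Acad. Sci. Paris} \textbf{351} (2013),
911--914.

\bibitem{kp}
Kaletha T., Prasad G., Bruhat--Tits theory: a new approach, \textit{New Mathematical Monographs}, Vol.~44, Cambridge
University Press, Cambridge, 2023.

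\bibitem{klq}
Kaliszewski S., Landstad M.B., Quigg J., Hecke $C^*$-algebras, Schlichting completions and Morita equivalence,
\textit{Proc. Edinb. Math. Soc.} \textbf{51} (2008), 657--695.

\bibitem{kas}
Kassabov M., Subspace arrangements and property T, \textit{Groups Geom. Dyn.} \textbf{5} (2011), 445--477.

\bibitem{ms}
Meyer R., Solleveld M., Resolutions for representations of reductive $p$-adic groups via their buildings,
\textit{J.~Reine Angew. Math.} \textbf{647} (2010), 115--150.

\bibitem{opp}
Oppenheim I., Property (T) for groups acting on affine buildings, preprint, 2024.

\bibitem{pal}
Palma R., Quasi-symmetric group algebras and $C^*$-completions of Hecke algebras, in Operator Algebra and Dynamics,
\textit{Springer Proc. Math. Stat.}, Vol.~58, Springer, Heidelberg, 2013, 253--271.

\bibitem{par}
Parkinson J., Buildings and Hecke algebras, \textit{J.~Algebra} \textbf{297} (2006), 1--49.

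\bibitem{rr}
R\'emy B., Ronan M., Topological groups of Kac--Moody type, right-angled twinnings and their lattices, \textit{Comment.
Math. Helv.} \textbf{81} (2006), 191--219.

\bibitem{ren}
Renault J., Induced representations and hypergroupoids, \textit{SIGMA} \textbf{10} (2014), 057, arXiv:1402.0072.

\bibitem{rie}
Rieffel M.A., Induced representations of $C^*$-algebras, \textit{Adv. Math.} \textbf{13} (1974), 176--257.

\bibitem{ss}
Schneider P., Stuhler U., Representation theory and sheaves on the Bruhat--Tits building, \textit{Inst. Hautes \'Etudes
Sci. Publ. Math.} \textbf{85} (1997), 97--191.

\bibitem{vog}
Vogan D.A., Unitarizability of certain series of representations, \textit{Ann. of Math.} \textbf{120} (1984), 141--187.

\end{thebibliography}
\end{document}
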